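# The Zhang–Berger Region for Multiple Descriptions Is Suboptimal by a Factor of Exactly 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work concerns the compression of a discrete memoryless source into two descriptions, which are decoded both separately and jointly. The best known inner bound to the rate-distortion region is due to Zhang and Berger (1987), and its optimality has been an open question. It is shown that the bound is not optimal. The proof uses a code with two layers: i) an inner layer of fixed finite length, during which every decoder holds its output constant, and ii) an outer layer of unbounded length, which repairs the inner blocks that fail. The worst-case loss of the Zhang–Berger region is determined exactly. For every source, multiplying an achievable rate pair by 3/2 gives a pair in that region. For suitable sources, its minimum sum rate exceeds the true minimum by a factor arbitrarily close to 3/2, and by arbitrarily many bits. Applying the bound to blocks of any fixed length $k$ does not improve the factor, and the alphabets of the examples do not depend on $k$.

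## I. Introduction

Multiple descriptions (MD) coding protects a compressed source against the loss of a packet. An encoder produces two descriptions of the source. Each of two side decoders receives one description, and a central decoder receives both. Each decoder has its own fidelity criterion. Descriptions that are good individually tend to resemble each other, and whatever they share is wasted at the central decoder. The problem is to find the optimal trade-off among the two rates and the three distortions [2].

El Gamal and Cover [3] gave the first general inner bound. It is tight for the quadratic Gaussian source [4], when the sum rate has no excess over the central decoder's rate-distortion function [5], and when one side decoder must recover a function of the source [6]. Zhang and Berger [7] showed that it is not tight in general. They enlarged it by placing a common codeword in both descriptions, and the result is known as the ZB region. A later formulation [8] gives the same region for two descriptions [9]. Under squared error, random coding comes within a constant number of bits of the optimum [11]. For three or more descriptions, further gains come from combinatorial message sharing [12] and from coset codes [13]. For two descriptions, to our knowledge, no achievable point outside the ZB region has been exhibited; see [10, Ch. 13] for background.

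Shirani and Pradhan [1] improved the best known bound for a different problem, distributed source coding. Their starting point is a form of coordination that is free when two sources share a component, but which single-letter codes lose once that component is perturbed with probability $\epsilon$. They recover it with an inner code of constant length, short enough to survive the perturbation, followed by a long outer code. Their work builds on [14], [15].

In this paper, we apply this two-layer idea to the MD problem. There is only one encoder, so the coordination at stake is between the outputs of the two side decoders. A source letter is either idle or, with probability about $\epsilon$, a random set of vertices of a bipartite graph. Each vertex is present with probability $2^{-\lambda}$. Each side decoder must name a present vertex on its own side of the graph. The central decoder must name an edge whose two endpoints are present.

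Informally, naming one present vertex costs $\lambda$ bits per non-idle letter. If the two side decoders name adjacent vertices, the central decoder needs nothing more, and the total is $2\lambda$. Otherwise a third vertex is needed, and the total is $3\lambda$. We choose a graph all of whose small subgraphs are sparse. In such a graph, a single-letter code pays about $\lambda$ extra bits to make the vertices adjacent, so it spends $3\lambda$ either way. The graph as a whole, however, has so many edges that one edge can serve a whole block containing many non-idle letters. The price of adjacency is then paid once per block. The block must be long enough to spread this price, and short enough for some edge to survive it. The right length is of order $1/\epsilon$.

Two other ideas are borrowed. Random graphs that are locally sparse and globally rich go back to Erdős [16]. Letting a single act of coordination serve several independent instances resembles the counterexamples to perfect parallel repetition [17]. Results of the same kind as ours are known in channel coding, for the Han–Kobayashi region [18] and, recently, for Marton's region [19]. The proofs here do not use them.

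Section II formulates the problem and recalls the ZB region. Section III states the results. Section IV analyzes the two-layer code, and Section V bounds the performance of the ZB scheme. Section VI combines the two, and Section VII concludes.

## II. Preliminaries

### A. Notation

Logarithms are to base 2, and $\ln$ is the natural logarithm. We write $[1,n]$ for $\{1,\dots,n\}$, $X(i)$ for the $i$th entry of $X^n$, and $\mathbb 1\{\cdot\}$ for an indicator. All alphabets are finite. We use two standard facts about relative entropy. For any distribution $Q_W$,
$$
I(X;W)\le \mathbb E\,D(P_{W|X}\|Q_W). \tag{1}
$$
For any positive function $Z$, the Donsker–Varadhan inequality states that
$$
D(P\|Q)\ge \mathbb E_P\log Z-\log \mathbb E_Q Z. \tag{2}
$$

### B. Problem Formulation

**Definition 1 (MD Source).** An MD source consists of a distribution $P_X$ on $\mathcal X$ and three distortion functions $d_j:\mathcal X\times\widehat{\mathcal X}_j\to[0,\infty)$, $j\in\{0,1,2\}$. The sequence $X^n$ is i.i.d. with distribution $P_X$.

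**Definition 2 (MD Code).** An $(n,\Theta_1,\Theta_2)$ code maps $X^n$ to two indices $M_1\in[1,\Theta_1]$ and $M_2\in[1,\Theta_2]$. For $j=1,2$, side decoder $j$ computes $\widehat X_j^n$ from $M_j$. The central decoder computes $\widehat X_0^n$ from $(M_1,M_2)$.

**Definition 3 (Achievable Region).** Let $\Delta=(\Delta_0,\Delta_1,\Delta_2)$. The tuple $(R_1,R_2,\Delta)$ is achievable if, for every $\delta>0$ and all large $n$, some code satisfies
$$
\frac1n\log\Theta_j\le R_j+\delta\quad(j=1,2),\qquad
\frac1n\sum_{i=1}^n\mathbb E\,d_j\big(X(i),\widehat X_j(i)\big)\le\Delta_j+\delta\quad(j=0,1,2).
$$
The set of achievable tuples is denoted by $\mathcal{RD}^*$.

### C. Prior Works

We use the ZB region in the form given in [8] and [10, Ch. 13]. It is equivalent to the original form [9].

**Theorem 1 (ZB Achievable Region [7], [8]).** Let $\mathcal{RD}_{ZB}$ be the closure of the set of tuples for which some finite $\mathcal W$ and some $P_{W,\widehat X_0,\widehat X_1,\widehat X_2|X}$ satisfy
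$$
\begin{aligned}
R_1&\ge I(X;W,\widehat X_1),\\
R_2&\ge I(X;W,\widehat X_2),\\
R_1+R_2&\ge 2I(X;W)+I(X;\widehat X_0,\widehat X_1,\widehat X_2|W)+I(\widehat X_1;\widehat X_2|W),
\end{aligned} \tag{3}
$$
and $\Delta_j\ge\mathbb E\,d_j(X,\widehat X_j)$ for $j=0,1,2$. Then $\mathcal{RD}_{ZB}\subseteq\mathcal{RD}^*$.

The region is convex, since a time-sharing variable can be included in $W$. No bound on $|\mathcal W|$ is imposed in this paper.

**Definition 4 ($k$-Letter ZB Region).** Regard $X^k$ as one source letter, with each distortion averaged over the $k$ positions. The region $\mathcal{RD}_{ZB}^{(k)}$ consists of the tuples $(R_1,R_2,\Delta)$ such that $(kR_1,kR_2,\Delta)$ lies in the ZB region of this source.

Product test channels and Theorem 1 give
$$
\mathcal{RD}_{ZB}=\mathcal{RD}_{ZB}^{(1)}\subseteq\mathcal{RD}_{ZB}^{(k)}\subseteq\mathcal{RD}^*.
$$
Let $S^*$ and $S_k$ be the infima of $R_1+R_2$ at $\Delta=(0,0,0)$ over $\mathcal{RD}^*$ and $\mathcal{RD}_{ZB}^{(k)}$, respectively.

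## III. The Worst-Case Loss of the Zhang–Berger Region

The first result limits how much the ZB region can lose.

**Theorem 2 (Guarantee).** For every MD source,
$$
(R_1,R_2,\Delta)\in\mathcal{RD}^*\quad\Longrightarrow\quad\left(\tfrac32R_1,\tfrac32R_2,\Delta\right)\in\mathcal{RD}_{ZB}.
$$

*Proof.* See Appendix A.

This is an elementary consequence of successive refinement [20]. The main result of the paper is that the guarantee cannot be improved.

**Theorem 3 (Suboptimality).** For every $\gamma>0$ there are finite alphabets, $\{0,1\}$-valued distortion functions, a constant $c>0$, and source distributions $P_\epsilon$, $\epsilon\in(0,1]$, with the following properties.

1. For every $\epsilon$, we have $0<S^*<\infty$.
2. If $k=1$ or $k\epsilon\le c$, then
$$
S_k\ge\left(\tfrac32-\gamma\right)S^*.
$$
3. For $\epsilon=1$, we have $S_1-S^*\ge1/\gamma$.

**Corollary 1.** The ZB region is not the rate-distortion region of the MD problem. For every $k$, the smallest factor for which Theorem 2 holds with $\mathcal{RD}^{(k)}_{ZB}$ in place of $\mathcal{RD}_{ZB}$ is $3/2$. Moreover, there are fixed alphabets and distortion functions on which no $k$-letter ZB region is tight for all source distributions.

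*Proof.* The factor $3/2$ suffices by Theorem 2. For the remaining claims, take $\gamma<1/2$ and $\epsilon=\min\{1,c/k\}$ in Theorem 3. ∎

**Remark 1.** The code that outperforms the ZB scheme has an inner length of order $1/\epsilon$. Part 2 shows that this order is necessary. Any inner code of length at most $c/\epsilon$, followed by a ZB outer code, suffers nearly the full loss.

The sources used in Theorem 3 are defined next. Let $G$ be a bipartite graph with sides $\mathcal A$ and $\mathcal B$, each of size $N$, and with a nonempty edge set $\mathcal E$. An edge is regarded as a set of two vertices.

**Definition 5 (Graph Source).** Fix $\sigma\in(0,1)$ and $\epsilon\in(0,1]$. Let $T$ be a random vertex set that contains each vertex independently with probability $\sigma$. Independently of $T$, a letter is *active* with probability $\epsilon$. Set
$$
X=\begin{cases}T,&\text{if the letter is active and $T$ contains an edge},\\ \star,&\text{otherwise}.\end{cases}
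$$
The reconstruction alphabets are $\widehat{\mathcal X}_1=\mathcal A$, $\widehat{\mathcal X}_2=\mathcal B$ and $\widehat{\mathcal X}_0=\mathcal E$. All distortions are zero when $x=\star$. Otherwise,
$$
d_1(x,a)=\mathbb 1\{a\notin x\},\qquad d_2(x,b)=\mathbb 1\{b\notin x\},\qquad d_0(x,e)=\mathbb 1\{e\not\subseteq x\}.
$$

The alphabets and distortion functions do not depend on $\epsilon$. We need two properties of the graph.

**Definition 6 (Sparse and Rich Graphs).** The graph is *$(d,s)$-sparse* if every set of $j\le s$ vertices spans at most $dj$ edges. For a given $\sigma$, it is *$(m,\eta)$-rich* if a random set, containing each vertex independently with probability $\sigma^m$, contains no edge with probability at most $\eta$.

The proof of Theorem 3 has three parts. Richness gives a good two-layer code. Sparsity forces the ZB scheme to use a large sum rate. Finally, a random graph has both properties.

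## IV. The Two-Layer Coding Scheme

**Proposition 1.** Let $G$ be $(m,\eta)$-rich, with $m\ge1$. Fix $n\ge1$, let $J$ be binomial with parameters $(n,\epsilon)$, and define
$$
\beta=m\eta+\mathbb E\big[J\,\mathbb 1\{J>m\}\big].
$$
For the graph source, the rates
$$
R_1=R_2=\frac{1+(1+2\beta)\log N}{n} \tag{4}
$$
are achievable with $\Delta=(0,0,0)$.

*Proof.* We construct a test channel for a block of $n$ letters, and then apply the outer code. Call an edge $e$ *admissible* for the letter $x$ if $d_0(x,e)=0$. Every letter has an admissible edge. Let $\mathcal F$ be the event that no edge is admissible for all $n$ letters of the block.

**Step 1. The inner layer.** If $\mathcal F$ does not occur, choose by a fixed rule an edge $\{A,B\}$ that is admissible throughout the block. Set $W=0$ and
$$
\widehat X_1(i)=A,\qquad\widehat X_2(i)=B,\qquad\widehat X_0(i)=\{A,B\},\qquad i\in[1,n].
$$

**Step 2. Failed blocks.** If $\mathcal F$ occurs, draw edges $E(1),\dots,E(n)$ independently, with $E(i)$ uniform among the edges admissible for $X(i)$. Set $W=E^n$. Let $\widehat X_0(i)=E(i)$, and let $\widehat X_1(i)$ and $\widehat X_2(i)$ be its endpoints in $\mathcal A$ and $\mathcal B$.

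In both cases all three distortions are zero.

**Step 3. The cost of the failures.** Identify $J$ with the number of active letters in the block. Suppose that $J=j\le m$. The intersection of the $j$ sets $T$ belonging to the active letters contains each vertex independently with probability $\sigma^j\ge\sigma^m$. Any edge in this intersection is admissible throughout the block. Hence $P(\mathcal F\mid J=j)\le\eta$, and
$$
\mathbb E[J\,\mathbb 1_{\mathcal F}]\le\beta.
$$

Let $Q_W$ put mass $1/2$ on $0$ and spread the remaining mass uniformly over $\mathcal E^n$. Outside $\mathcal F$, the divergence $D(P_{W|X^n}\|Q_W)$ equals 1. On $\mathcal F$, it is at most $1+J\log|\mathcal E|$, since $E(i)$ is uniform on $\mathcal E$ whenever $X(i)=\star$. Using (1) and $|\mathcal E|\le N^2$,
$$
I(X^n;W)\le1+2\beta\log N. \tag{5}
$$

**Step 4. The outer layer.** Apply Theorem 1 to the $n$-letter source with this test channel. Given $W$, each side reconstruction takes at most $N$ values. Therefore
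$$
I(X^n;W,\widehat X_j^n)\le I(X^n;W)+\log N,\qquad j=1,2.
$$
The central reconstruction is a function of the two side reconstructions, so
$$
\begin{aligned}
I(X^n;\widehat X_0^n,\widehat X_1^n,\widehat X_2^n|W)+I(\widehat X_1^n;\widehat X_2^n|W)
&\le H(\widehat X_1^n,\widehat X_2^n|W)+I(\widehat X_1^n;\widehat X_2^n|W)\\
&=H(\widehat X_1^n|W)+H(\widehat X_2^n|W)\le2\log N.
\end{aligned}
$$
Together with (5), these bounds show that the rates (4) satisfy the $n$-letter form of (3). ∎

**Remark 2.** The two terms of (4) pull in opposite directions. The cost $(\log N)/n$ of naming a vertex decreases with $n$. The repair term $\beta$ becomes large once $n\epsilon$ exceeds $m$. Thus the inner length stays finite while the outer length tends to infinity, as in [1]. The interleaver of [1] is not needed here, because the outer code acts on whole inner blocks.

## V. A Lower Bound on the Zhang–Berger Sum Rate

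**Proposition 2.** Let $\sigma=2^{-\lambda}$ for a positive integer $\lambda$, and let $G$ be $(d,4/\sigma)$-sparse with $d\ge1$. Suppose that $k=1$ or $k\epsilon\le\sigma^6$. Then every tuple in $\mathcal{RD}_{ZB}^{(k)}$ for the graph source satisfies
$$
R_1+R_2\ge3\lambda\big(P(X\ne\star)-\Delta_0-\Delta_1-\Delta_2\big)-17\epsilon\sqrt d. \tag{6}
$$

Sparsity enters only through the following lemma.

**Lemma 1.** Let $G$ and $\sigma$ be as in Proposition 2. Let $p$ and $q$ be distributions on $\mathcal A$ and $\mathcal B$. For a vertex set $t$, define
$$
\alpha(t)=\sum_{\{a,b\}\in\mathcal E:\ \{a,b\}\subseteq t}p(a)\,q(b).
$$
Then
$$
\mathbb E\sqrt{\alpha(T)/\sigma^3}\le C,\qquad\text{where }C=3\sqrt{2d}.
$$

*Proof.* See Appendix B.

*Proof of Proposition 2.* Inequality (6) is preserved under limits, so it suffices to prove it for a tuple given by one test channel. Write $A^k$, $B^k$ and $E^k$ for the reconstructions of decoders 1, 2 and 0. Let $P$ be the joint distribution of $(X^k,W,A^k,B^k,E^k)$.

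**Step 1. The sum rate as two divergences.** Define the reference distribution
$$
Q=P_{X^k}\,P_W\,P_{A^k|W}\,P_{B^k|W}\,P_{E^k|A^k,B^k,W},
$$
with conditional distributions chosen arbitrarily on null events. Under $Q$, the source is independent of all other variables, and $A^k$ and $B^k$ are independent given $W$. Moreover,
$$
D(P\|Q)=I(X^k;W,A^k,B^k,E^k)+I(A^k;B^k|W).
$$
The last inequality of (3) therefore reads
$$
k(R_1+R_2)\ge D(P_{X^k,W}\|Q_{X^k,W})+D(P\|Q). \tag{7}
$$

**Step 2. Test functions.** Let $\alpha_{i,w}$ be the function of Lemma 1 for $p=P_{A(i)|W=w}$ and $q=P_{B(i)|W=w}$. Put
$$
\varphi_{i,w}(t)=\sqrt{1+\alpha_{i,w}(t)/\sigma^3}.
$$
Let $V(i)=\{A(i),B(i)\}\cup E(i)$ be the set of vertices named at position $i$. It has at least two elements. It has exactly two if and only if $E(i)=\{A(i),B(i)\}$.

If $X(i)=\star$, set $F_i=H_i=1$. Otherwise, set
$$
F_i=\varphi_{i,W}(X(i)),\qquad
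H_i=1+\sigma^{-3}\,\mathbb 1\{V(i)\subseteq X(i)\}\times
\begin{cases}1,&|V(i)|\ge3,\\[2pt] 1/F_i,&|V(i)|=2.\end{cases}
$$
Both variables lie in $[1,1+\sigma^{-3}]$, and $F_i$ depends only on $(X(i),W)$.

Suppose that $X(i)\neq\star$ and that all three distortions at position $i$ are zero. Then $V(i)\subseteq X(i)$, and $F_iH_i\ge\sigma^{-3}$ in both cases. A union bound over the three decoders gives
$$
\sum_{i=1}^k\mathbb E_P\log(F_iH_i)\ge3\lambda k\big(P(X\ne\star)-\Delta_0-\Delta_1-\Delta_2\big). \tag{8}
$$

**Step 3. Means under the reference distribution.** For every vertex set $t$, we have $P(X=t)\le\epsilon P(T=t)$. Since $\sqrt{1+x}-1\le\sqrt x$, Lemma 1 gives
$$
\mathbb E_Q[F_i-1]\le\epsilon C. \tag{9}
$$

We bound the two cases in $H_i-1$ separately.

- Under $Q$, the letter $X(i)$ is independent of $V(i)$. The set $T$ contains three given vertices with probability $\sigma^3$. Hence the case $|V(i)|\ge3$ contributes at most $\epsilon$.
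- The case $|V(i)|=2$ requires $\{A(i),B(i)\}$ to be an edge contained in $X(i)$. Given $W=w$ and $X(i)=t$, this has $Q$-probability $\alpha_{i,w}(t)$. With $x=\alpha_{i,w}(t)/\sigma^3$, the conditional contribution is at most $x/\sqrt{1+x}\le\sqrt x$. By Lemma 1, this case contributes at most $\epsilon C$.

Consequently,
$$
\mathbb E_Q[H_i-1]\le\epsilon(1+C). \tag{10}
$$

**Step 4. Products over the block.** Let $Z_i$ denote $F_i-1$ for all $i$, or $H_i-1$ for all $i$. In either case,
$$
0\le Z_i\le\sigma^{-3}\,\mathbb 1\{X(i)\ne\star\},
$$
and the indicators are independent with means at most $\epsilon$. Expanding the product gives
$$
\mathbb E_Q\prod_{i=1}^k(1+Z_i)\le1+\sum_{i=1}^k\mathbb E_QZ_i+\sum_{j=2}^k\binom kj(\epsilon\sigma^{-3})^j.
$$
The last sum is empty when $k=1$. Otherwise, $y=k\epsilon\sigma^{-3}\le1$, and the sum is at most $e^y-1-y\le y^2\le k\epsilon$. Here we used $k\epsilon\le\sigma^6$. By (9), (10) and $\log(1+x)\le x\log e$,
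$$
\log\mathbb E_Q\prod_iF_i+\log\mathbb E_Q\prod_iH_i\le k\epsilon(2C+3)\log e\le17k\epsilon\sqrt d. \tag{11}
$$

**Step 5. Conclusion.** Apply (2) to the first divergence in (7) with the test function $\prod_iF_i$, and to the second with $\prod_iH_i$. Substituting (8) and (11) and dividing by $k$ gives (6). ∎

## VI. Proof of Theorem 3

The next lemma supplies a graph to which both propositions apply.

**Lemma 2.** Let $r\ge4$ and $\ell\ge3$ be integers, and put
$$
\sigma=2^{-r},\qquad L=2^{r\ell},\qquad N=L^{r+1}.
$$
There is a bipartite graph with $N$ vertices on each side that is $(2r+4,\,4/\sigma)$-sparse and $(r\ell,\,6e^{-L/8})$-rich.

*Proof.* See Appendix C.

Fix $r\ge4$. Write $m=r\ell$ and $\eta=6e^{-L/8}$, and choose $\ell\ge3$ so large that
$$
m\eta+\sqrt2\,m\,e^{-\ell/(4r)}\le\frac1{2r+2}. \tag{12}
$$
This is possible because the left side tends to zero as $\ell\to\infty$. Let $P_\epsilon$ be the graph source built on the graph of Lemma 2. The graph depends on $r$ and $\ell$ only.

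**The achievable sum rate.** Take the inner length
$$
n=\left\lfloor\frac{(r-1)\ell}{\epsilon}\right\rfloor\ge\frac{(r-2)\ell}{\epsilon}.
$$
Then $\mathbb EJ\le(r-1)\ell$ and $\mathbb EJ^2\le m+m^2\le2m^2$. With $z=r/(r-1)$, Markov's inequality gives
$$
P(J>m)\le z^{-m}\,\mathbb Ez^J\le z^{-m}e^{(z-1)\mathbb EJ}\le e^{\ell(1-r\ln z)}\le e^{-\ell/(2r)}.
$$
The last step uses $\ln z\ge1/r+1/(2r^2)$. By the Cauchy–Schwarz inequality and (12), the quantity $\beta$ of Proposition 1 is at most $1/(2r+2)$.

Since $\log N=(r+1)r\ell$, the numerator of (4) is at most $1+(r+2)r\ell\le(r+3)r\ell$. Therefore
$$
S^*\le2\epsilon\,\frac{r(r+3)}{r-2}. \tag{13}
$$

**The ZB sum rate.** Since $\sigma\ge\sigma^m$, richness gives
$$
P(X\neq\star)\ge\epsilon(1-\eta)\ge\epsilon(1-1/r).
$$
Let $c=2^{-6r}$. Proposition 2, with $\lambda=r$ and $d=2r+4$, shows that
$$
S_k\ge\epsilon\left(3r-3-17\sqrt{2r+4}\right)\qquad\text{if }k=1\text{ or }k\epsilon\le c. \tag{14}
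$$

**Comparison.** The ratio of the right sides of (14) and (13) does not depend on $\epsilon$, and it tends to $3/2$ as $r\to\infty$. At $\epsilon=1$, their difference is $r-O(\sqrt r)$. Taking $r$ large proves Parts 2 and 3. For such $r$, (14) gives $S_1>0$, and Theorem 2 gives $S^*\ge\frac23S_1>0$. With (13), this proves Part 1. ∎

**Remark 3.** The gap does not depend on requiring exactly zero distortion. If each $\Delta_j$ is at most $\epsilon/r$, then (13) remains valid, and (6) lowers the right side of (14) by at most $9\epsilon$. The limiting ratio is still $3/2$.

## VII. Conclusions

The Zhang–Berger region is not the rate-distortion region for two descriptions. In the worst case it loses a factor of exactly $3/2$ in rate, and so does each of its finite-letter extensions. The gain comes from an inner layer of finite length, which pays for coordinating the two side decoders once per block instead of once per letter.

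The examples have very large alphabets, and the source distribution that defeats the $k$-letter region depends on $k$. The results do not decide whether the ZB region is tight for the binary symmetric source with Hamming distortion. They also do not decide whether some other single-letter expression describes the rate-distortion region.

## Appendix A: Proof of Theorem 2

Fix $\delta>0$ and a code as in Definition 3. Let $U$ be uniform on $[1,n]$ and independent of the source. Put $X=X(U)$ and $\widehat X_j=\widehat X_j(U)$. These variables satisfy the distortion constraints within $\delta$. Since the source is i.i.d., for $j=1,2$,
$$
I(X;\widehat X_j)\le\frac1n\sum_{i=1}^nI\big(X(i);M_j\big)\le\frac1nI(X^n;M_j)\le R_j+\delta.
$$
In the same way,
$$
I(X;\widehat X_0,\widehat X_1,\widehat X_2)\le R_1+R_2+2\delta.
$$

Choose $W=\widehat X_1$ in (3). The three right sides become
$$
I(X;\widehat X_1),\qquad I(X;\widehat X_1,\widehat X_2),\qquad I(X;\widehat X_1)+I(X;\widehat X_0,\widehat X_1,\widehat X_2).
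$$
Letting $\delta\to0$ shows that $(R_1,R_1+R_2,\Delta)\in\mathcal{RD}_{ZB}$. By symmetry, $(R_1+R_2,R_2,\Delta)\in\mathcal{RD}_{ZB}$.

If $R_1=R_2=0$, the proof is complete. Otherwise, mix the two tuples with weight $R_1^2/(R_1^2+R_2^2)$ on the second. The resulting rates are
$$
\left(1+\frac{R_1R_2}{R_1^2+R_2^2}\right)(R_1,R_2).
$$
The factor is at most $3/2$, and $\mathcal{RD}_{ZB}$ is closed under increasing the rates. ∎

## Appendix B: Proof of Lemma 1

Let $M=1/\sigma$, which is an integer. Give each vertex $v$ the weight $\mu(v)=p(v)$ if $v\in\mathcal A$, and $\mu(v)=q(v)$ if $v\in\mathcal B$. The total weight is 2. Call a vertex *heavy* if its weight exceeds $\sigma$, and *light* otherwise. There are at most $2M$ heavy vertices.

Write $\alpha=\alpha'+\alpha''$, where $\alpha'$ sums over the edges with two light endpoints and $\alpha''$ sums over the other edges. Then $\sqrt\alpha\le\sqrt{\alpha'}+\sqrt{\alpha''}$.

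**Edges with two light endpoints.** On either side of the graph, the vector of light weights belongs to the polytope
$$
\Big\{x:\ 0\le x(v)\le\sigma,\ \sum_vx(v)\le1\Big\}.
$$
Its extreme points are $\sigma$ times the indicators of sets of at most $M$ vertices. A bilinear form is maximized at a pair of extreme points, and two such sets together span at most $2dM$ edges. Hence the sum of $p(a)q(b)$ over the light edges is at most $2dM\sigma^2=2d\sigma$.

Each edge is contained in $T$ with probability $\sigma^2$. By Jensen's inequality,
$$
\mathbb E\sqrt{\alpha'(T)}\le\sqrt{2d}\;\sigma^{3/2}. \tag{15}
$$

**Edges with a heavy endpoint.** Let $G''$ be the graph formed by these edges. We claim that every nonempty subgraph of $G''$ has a vertex of degree at most $2d$.

Suppose that some subgraph has minimum degree greater than $2d$. Let $h$ be its number of heavy vertices, so that $1\le h\le2M$. There are two cases.

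- If it has at most $h$ light vertices, then it has at most $4M$ vertices in total, and more than $d$ edges per vertex.
- Otherwise, keep its heavy vertices and any $h$ of its light vertices. In $G''$, all neighbors of a light vertex are heavy. So these $2h\le4M$ vertices span more than $2dh$ edges.

Both cases contradict sparsity, which proves the claim.

Repeatedly delete a vertex of degree at most $2d$, and direct its remaining edges away from it. This orients $G''$ so that every out-degree is at most $2d$. Write $u\to v$ for a directed edge, and let $T_v=\mathbb 1\{v\in T\}$. Grouping the edges by their heads,
$$
\sqrt{\alpha''(T)}\le\sum_vT_v\sqrt{\mu(v)\sum_{u:\,u\to v}T_u\,\mu(u)}.
$$
The variable $T_v$ is independent of the inner sum. By Jensen's inequality and then the Cauchy–Schwarz inequality,
$$
\begin{aligned}
\mathbb E\sqrt{\alpha''(T)}
&\le\sigma^{3/2}\sum_v\sqrt{\mu(v)\sum_{u:\,u\to v}\mu(u)}\\
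&\le\sigma^{3/2}\sqrt{\sum_v\mu(v)}\,\sqrt{\sum_u\mu(u)\,\mathrm{outdeg}(u)}
\;\le\;\sqrt{8d}\;\sigma^{3/2}.
\end{aligned} \tag{16}
$$
Adding (15) and (16) gives the constant $3\sqrt{2d}$. ∎

## Appendix C: Proof of Lemma 2

Make each of the $N^2$ pairs an edge independently with probability $1/L$. Put $d=2r+4$.

**Sparsity.** Let $1\le j\le4/\sigma=2^{r+2}$. Since $r\ge4$ and $\ell\ge3$, we have $j\le\sqrt L$. The probability that some $j$ vertices span at least $dj$ edges is at most
$$
(2N)^j\binom{j^2}{dj}L^{-dj}
\le\left[2N\Big(\frac{ej}{dL}\Big)^{d}\right]^j
\le\left[2L^{r+1}L^{-d/2}\right]^j
=\Big(\frac2L\Big)^j.
$$
Summing over $j$ shows that sparsity fails with probability less than $1/2$.

**Richness.** Let $T'$ contain each vertex independently with probability $\sigma^{r\ell}=L^{-r}$, independently of the graph. The number of vertices of $T'$ on each side is binomial with mean $L$. By the Chernoff bound, it is less than $L/2$ with probability at most $e^{-L/8}$.

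If both sides have at least $L/2$ vertices, then $T'$ contains no edge with probability at most
$$
(1-1/L)^{L^2/4}\le e^{-L/4}.
$$
Averaged over the graph, the probability that $T'$ contains no edge is thus at most $3e^{-L/8}$. By Markov's inequality, richness with $\eta=6e^{-L/8}$ fails with probability at most $1/2$.

The two failure probabilities sum to less than one, so some graph has both properties. ∎

## References

[1] F. Shirani and S. S. Pradhan, "A new achievable rate-distortion region for distributed source coding," arXiv:1906.08810, 2019.

[2] J. K. Wolf, A. D. Wyner, and J. Ziv, "Source coding for multiple descriptions," *Bell Syst. Tech. J.*, vol. 59, 1980.

[3] A. El Gamal and T. M. Cover, "Achievable rates for multiple descriptions," *IEEE Trans. Inf. Theory*, vol. 28, 1982.

[4] L. Ozarow, "On a source-coding problem with two channels and three receivers," *Bell Syst. Tech. J.*, vol. 59, 1980.

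[5] R. Ahlswede, "The rate-distortion region for multiple descriptions without excess rate," *IEEE Trans. Inf. Theory*, vol. 31, 1985.

[6] F.-W. Fu and R. W. Yeung, "On the rate-distortion region for multiple descriptions," *IEEE Trans. Inf. Theory*, vol. 48, 2002.

[7] Z. Zhang and T. Berger, "New results in binary multiple descriptions," *IEEE Trans. Inf. Theory*, vol. 33, 1987.

[8] R. Venkataramani, G. Kramer, and V. K. Goyal, "Multiple description coding with many channels," *IEEE Trans. Inf. Theory*, vol. 49, 2003.

[9] J. Wang, J. Chen, L. Zhao, P. Cuff, and H. Permuter, "On the role of the refinement layer in multiple description coding and scalable coding," *IEEE Trans. Inf. Theory*, vol. 57, 2011.

[10] A. El Gamal and Y.-H. Kim, *Network Information Theory*. Cambridge University Press, 2011.

[11] L. Lastras-Montaño and V. Castelli, "Near sufficiency of random coding for two descriptions," *IEEE Trans. Inf. Theory*, vol. 52, 2006.

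[12] K. B. Viswanatha, E. Akyol, and K. Rose, "Combinatorial message sharing and a new achievable region for multiple descriptions," *IEEE Trans. Inf. Theory*, vol. 62, 2016.

[13] F. Shirani and S. S. Pradhan, "An achievable rate-distortion region for multiple descriptions source coding based on coset codes," *IEEE Trans. Inf. Theory*, vol. 64, 2018.

[14] G. Dueck, "A note on the multiple access channel with correlated sources," *IEEE Trans. Inf. Theory*, vol. 27, 1981.

[15] A. B. Wagner, B. G. Kelly, and Y. Altuğ, "Distributed rate-distortion with common components," *IEEE Trans. Inf. Theory*, vol. 57, 2011.

[16] P. Erdős, "On circuits and subgraphs of chromatic graphs," *Mathematika*, vol. 9, 1962.

[17] U. Feige, "On the success probability of the two provers in one-round proof systems," in *Proc. 6th Structure in Complexity Theory Conf.*, 1991.

[18] C. Nair, L. Xia, and M. Yazdanpanah, "Sub-optimality of Han–Kobayashi achievable region for interference channels," in *Proc. IEEE Int. Symp. Inf. Theory*, 2015.

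[19] M. Huang, Y. Liu, and Y. Liu, "Sub-optimality of Marton's inner bound for the two-receiver broadcast channel," arXiv:2608.19869, 2026.

[20] B. Rimoldi, "Successive refinement of information: Characterization of the achievable rates," *IEEE Trans. Inf. Theory*, vol. 40, 1994.
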